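\documentclass[journal]{IEEEtran}
\usepackage[noadjust]{cite}
\usepackage[cmex10]{amsmath}
\usepackage{amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The exact asymptotic minimax risk for the reconstruction of
convex bodies, and estimators that attain it}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The minimax risk for reconstructing a convex body in $\R^d$ from $n$
noisy measurements of its support function in random directions is
determined exactly to first order, in every dimension and near every
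body. Under squared $L^2$ loss it equals $n^{-4/(d+3)}$ times an
explicit integral of the curvature function times a constant that
depends on $d$ alone. The constant is characterized as the value of a
minimax problem in white noise. A single estimator attains the bound at
all bodies simultaneously, and estimators running in polynomial time
come arbitrarily close to it. The same results hold for multivariate
convex regression. A key step uses the global entropy bound on mutual
information, ordinarily a tool for lower bounds, to prove the upper
bound.
\end{abstract}

\section{Introduction}\label{intro}
\IEEEPARstart{S}{uppose} that an unknown convex body $K\subset\R^d$,
$d\geq2$, has to be recovered from noisy values of its support function
$h_K(u):=\sup_{x\in K}\ip xu$. The data are pairs $(U_i,Y_i)$ with
\begin{equation}\label{model}
Y_i=h_K(U_i)+\sigma\xi_i,\qquad i=1,\dots,n.
\end{equation}
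The directions $U_i$ are drawn independently from a known positive
continuous density $q$ on the unit sphere $S^{d-1}$, the $\xi_i$ are
independent standard normal variables, independent of the directions,
and $\sigma>0$ is known. For a class $\mathcal L$ of convex bodies, the
minimax risk is
\begin{equation*}
R_n(\mathcal L):=\inf_{\hat h}\sup_{K\in\mathcal L}
\E_K\|\hat h-h_K\|_2^2,
\end{equation*}
where the norm is taken with respect to surface measure $du$. The
standard class is $\K^d(\Gamma)$, the bodies contained in the centered
ball of radius $\Gamma$.

The order of magnitude of this risk is well understood. Gardner,
Kiderlen and Milanfar~\cite{GKM} showed, for fixed directions, that
least squares converges at the rate $n^{-4/(d+3)}$ when $d\leq4$.
Guntuboyina~\cite{G11} proved a lower bound of this order in every
dimension, as an application of an $f$-divergence inequality involving
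global metric entropy. He later showed that regularized forms of least
squares attain the rate in every dimension~\cite{G12}. These estimators
are not known to be computable in polynomial time, and least squares
itself has a slower rate when $d\geq6$~\cite{KRG}. For the related
problem of convex regression, Kur and Putterman~\cite{KP} gave a
polynomial time estimator that is optimal up to logarithmic factors. In
the plane, Cai, Guntuboyina and Wei~\cite{CGW} obtained estimators that
adapt to the body, up to constant factors.

These results do not say how small the risk can actually be made, or
how its leading term depends on the body and on the design. Questions of
this kind have been answered for ellipsoids by Pinsker~\cite{Pinsker},
for Besov bodies by Donoho and Johnstone~\cite{DJ}, and for H\"older
classes under uniform loss by Korostelev~\cite{Kor}. Those solutions
rest on a reduction to independent coordinates or to a single linear
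functional. We know of no exact result for the integrated minimax risk
under a convexity constraint, even in one variable.

We shall prove such a result. Let $f_K$ be the curvature function of
$K$, that is, the product of the principal radii of curvature, which is
defined almost everywhere on $S^{d-1}$ for every $K$. Let $\N_\rho(K)$
be the set of bodies within Hausdorff distance $\rho$ of $K$.
Theorem~\ref{main} shows that, for \emph{every} convex body $K$,
\begin{multline}\label{headline}
\lim_{\rho\downarrow0}\lim_{n\to\infty}n^{4/(d+3)}R_n(\N_\rho(K))\\
=\kappa_{d-1}\int_{S^{d-1}}f_K(u)^{2/(d+3)}
\left(\frac{\sigma^2}{q(u)}\right)^{4/(d+3)}du,
\end{multline}
where the inner limit may be read as either an upper or a lower limit.
One sequence of estimators attains~\eqref{headline} at all bodies at
once. For every $\delta>0$, the right hand side plus $\delta$ is attained
in polynomial time. Thus neither ignorance of the curvature nor the need
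for a polynomial time algorithm costs even a constant factor.

Formula~\eqref{headline} also gives the exact asymptotics of
$R_n(\K^d(\Gamma))$, and it identifies a least favorable body and the
best design. The number $\kappa_{d-1}$ is defined in
section~\ref{const} as a limit. We do not have a closed form for it. In
this respect~\eqref{headline} resembles Zador's theorem on
quantization~\cite{Zador} and the asymptotic formulas for approximation
by polytopes~\cite{Gruber}.

The proof cuts the sphere into small blocks. Block decompositions and
rescaling were used by Low~\cite{Low} to obtain upper and lower bounds
for integrated risk. The difficulty is to make the two bounds meet. A
lower bound needs perturbations that vanish at the boundary of their
block, since only these can be combined without destroying convexity.
An estimator has to deal with arbitrary boundary behavior. In
section~\ref{bayes} we show that side information of small mutual
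information can be traded for a small increase in sample size. In
section~\ref{const} we combine this with the entropy inequality of Yang
and Barron~\cite{YB}, which is also the starting point of the global
bounds in~\cite{G11}, to show that the boundary condition has no effect
to first order.

In section~\ref{curv} we prove matching bounds for multivariate convex
regression. The upper bound has to hold uniformly over functions that
may be far from quadratic at any given scale. It relies on two facts
about convex functions whose proofs are postponed to
section~\ref{geom}. Section~\ref{bodies} contains the results for convex
bodies.

Throughout, $D:=d-1$ and $\gamma:=2/(D+4)$. We write $|P|$ for the
volume of $P\subset\R^D$, $Q_L:=[-L/2,L/2]^D$, and $aQ$ for the dilate of
a cube $Q$ about its center. For a symmetric matrix $A$ we put
$\psi_A(x):=\ip{Ax}{x}/2$.

\section{Bounds for the Bayes risk in white noise}\label{bayes}
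Let $P\subset\R^D$ be a bounded Borel set. To observe $v\in L^2(P)$ in
white noise of intensity $t>0$ is to observe the Gaussian process
$Z_t(f)$, $f\in L^2(P)$, with mean $\int_Pfv$ and covariance
$t^{-1}\int_Pff'$. The loss is the squared norm of $L^2(P)$. The
Kullback-Leibler divergence between the laws of $Z_t$ under $v$ and $v'$
is $t\|v-v'\|^2/2$, so their total variation distance is at most
$\sqrt t\,\|v-v'\|/2$.

Let $\theta$ be a random index with finitely many values, let
$v=v_\theta$, and let $m(t)$ be the Bayes risk. It is nonincreasing in
$t$. Only the projection of the data on the span of the $v_\theta$
matters, so this is a finite dimensional Gaussian channel. We shall use
two known facts about it. The first is the identity~\cite{GSV}
\begin{equation}\label{immse}
I(\theta;Z_t)=\frac12\int_0^tm(s)\,ds.
\end{equation}
The second is the inequality of Yang and Barron~\cite[Page 1571]{YB}
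(see also~\cite[Section III]{G11}): if every $v_\theta$ is within uniform
distance $\epsilon$ of one of $N$ functions, then
\begin{equation}\label{yb}
I(\theta;Z_t)\leq\log N+t\epsilon^2|P|/2.
\end{equation}

\begin{theorem}\label{side}
Let $Z'$ be a further observation that is conditionally independent of
$Z_t$ given $\theta$, and let $m'(t)$ be the Bayes risk when both are
available. Then, for $0<t_0<t_1$,
\begin{equation}\label{side.eq}
m(t_1)\leq m'(t_0)+\frac{2I(\theta;Z')}{t_1-t_0}.
\end{equation}
\end{theorem}
\begin{IEEEproof}
Apply~\eqref{immse} with and without conditioning on $Z'$. By conditional
independence,
\begin{align*}
\frac12\int_0^{t_1}(m-m')&=I(\theta;Z_{t_1})-I(\theta;Z_{t_1}|Z')\\
&=I(Z_{t_1};Z')\leq I(\theta;Z').
\end{align*}
The integrand is nonnegative, and on $[t_0,t_1]$ it is at least
$m(t_1)-m'(t_0)$.
\end{IEEEproof}
Integrating a derivative of mutual information in this way is a familiar
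device in coding theory; see for example~\cite{Montanari}. The next
lemma is a standard form of the minimax theorem. We include it because
we need the shape of the estimator.

\begin{lemma}\label{net}
Let $\V$ be totally bounded in $L^2(P)$. The minimax risk over $\V$ is
the supremum of the Bayes risks of finitely supported priors on $\V$. It
is approached by estimators of the form
\begin{equation}\label{rule}
\Psi(\zeta)=\frac{\sum_j\pi_jv_j\exp(t\zeta_j-t\|v_j\|^2/2)}
{\sum_j\pi_j\exp(t\zeta_j-t\|v_j\|^2/2)},
\end{equation}
where $\zeta_j:=Z_t(v_j)$ and $\pi$ is a prior on finitely many points
$v_j\in\V$.
\end{lemma}
\begin{IEEEproof}
Take a finite $\rho$-net $\{v_j\}\subset\V$, and let $\pi$ maximize the
Bayes risk $m_\pi$ among priors on the net. Its posterior mean
is~\eqref{rule}. Fix $j$, and let $r_s$ be the risk at $v_j$ of the
posterior mean for the prior $(1-s)\pi+s\delta_j$. The Bayes risk of
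this prior is at least $(1-s)m_\pi+sr_s$ and at most $m_\pi$. Hence
$r_s\leq m_\pi$, and letting $s\downarrow0$ shows that~\eqref{rule} has
risk at most $m_\pi$ on the net. Since $\Psi$ takes values in the convex
hull of $\V$, the total variation bound shows that its risk on $\V$ is at
most $m_\pi+O(\rho)$. Finally, no Bayes risk exceeds the minimax risk.
\end{IEEEproof}

\section{The constant $\kappa_D$}\label{const}
For a closed parallelepiped $P$ and a positive definite matrix $A$, let
$\U(P,A)$ be the set of functions $v:\R^D\to\R$ such that $v=0$ outside
$P$ and $v+\psi_A$ is convex. Let $R(P,A,t)$ be the minimax risk over
this class in white noise of intensity $t$ on $P$. We define
\begin{equation}\label{kappa}
\kappa=\kappa_D:=\sup_{L>0}L^{-D}R(Q_L,I,1).
\end{equation}

Two properties of these classes will be needed. First, the
distributional Hessian of $v\in\U(P,A)$ is a measure concentrated on $P$,
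so it satisfies
\begin{equation}\label{hess}
\nabla^2v\succeq-A\,1_P\,dx.
\end{equation}
Consequently, if $P_1,\dots,P_k\subset P$ have disjoint interiors and
$v_i\in\U(P_i,A)$, then $\sum v_i\in\U(P,A)$.

Second, for $v\in\U(Q_L,A)$ the convex function $v+\psi_A$ agrees with
$\psi_A$ outside $Q_L$. On $Q_L$ it is therefore bounded by $C\|A\|L^2$
and has Lipschitz constant at most $C\|A\|L$.
Bronshtein~\cite{Bron} proved that the convex functions on the unit cube
with uniform norm and Lipschitz constant at most 1 have metric entropy
at most $C_D\epsilon^{-D/2}$ in the uniform norm. By scaling, the uniform
covering numbers of $\U(Q_L,A)$ satisfy
\begin{equation}\label{entropy}
\log N(\epsilon)\leq C_DL^D(\|A\|/\epsilon)^{D/2}
\quad\text{for all }\epsilon>0.
\end{equation}

\begin{theorem}\label{dirichlet}
We have $0<\kappa<\infty$, and the supremum in~\eqref{kappa} is the limit
as $L\to\infty$. For all $P$, $A$ and $t$,
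\begin{equation}\label{dirichlet.eq}
R(P,A,t)\leq\kappa|P|(\det A)^\gamma t^{-2\gamma}.
\end{equation}
\end{theorem}
\begin{IEEEproof}
A prior on the two points $0$ and a small smooth bump gives $\kappa>0$.
By~\eqref{immse}, $m(1)\leq2I(\theta;Z_1)$ for every finite prior. So
\eqref{yb} and~\eqref{entropy} with $\epsilon=1$, together with
Lemma~\ref{net}, give $\kappa<\infty$.

Product priors and~\eqref{hess} show that
$R(P,I,1)\geq\sum_iR(P_i,I,1)$ when the $P_i\subset P$ have disjoint
interiors. Translates of any parallelepiped $P$ fill a proportion of
$Q_L$ that tends to 1 as $L\to\infty$. Hence
\begin{equation*}
R(P,I,1)/|P|\leq\liminf_{L\to\infty}L^{-D}R(Q_L,I,1)\leq\kappa.
\end{equation*}
This proves the statement about the limit, and~\eqref{dirichlet.eq} for
$A=I$, $t=1$. In general put
\begin{equation}\label{scale}
a:=(\det A)^{\gamma/2}t^{-\gamma},\qquad B:=(A/a)^{1/2},
\end{equation}
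so that $ta^2=\det B$. The substitution $v(x)=a\tilde v(Bx)$ turns the
problem $(P,A,t)$ into the problem $(BP,I,1)$, and it multiplies the risk
per unit volume by $a^2$.
\end{IEEEproof}

\begin{example}\normalfont
For $D=1$, the functions $x(L-x)/2$ and $-\min(x,L-x)^2/2$ on $[0,L]$
belong to $\U([0,L],1)$. Their squared distance is $L^5/48$, which
equals 4 when $L=192^{1/5}$. The uniform prior on these two points then
has Bayes risk $1-\E\tanh(1+\xi)\approx0.45$, with $\xi$ standard normal.
So $\kappa_1>0.15$.
\end{example}

We now remove the boundary condition. For $A\succeq0$, let
$\V(L,A,\eta)$ be the set of functions $v$ on $2Q_L$ such that
$v+\psi_A$ is convex and $|v|\leq\eta L^2$. Their restrictions to $Q_L$
are uniformly bounded and uniformly Lipschitz.

\begin{theorem}\label{free}
Let $\Lambda,\delta>0$ and $0<t_-\leq t_+$. There is $\eta>0$ such that,
for all $L>0$, $0\preceq A\preceq\Lambda I$ and $t\in[t_-,t_+]$, the
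minimax risk over $\V(L,A,\eta)$, with observation and loss on $Q_L$
only, is at most
\begin{equation}\label{free.eq}
\left(\kappa(\det A)^\gamma t^{-2\gamma}+\delta\right)L^D.
\end{equation}
\end{theorem}
\begin{IEEEproof}
Let $\lambda,\tau\in(0,1)$, and put $A':=A+\lambda I$ and
$P:=(1+\tau)Q_L$. Fix a smooth $\chi:\R^D\to[0,1]$ that equals 1 on $Q_1$
and has compact support in the interior of $(1+\tau)Q_1$. Choose $\eta$
so that $4\eta\|\nabla^2\chi\|\leq\lambda$ everywhere, and let
\begin{equation*}
b(x):=\eta L^2\left(2-4\chi(x/L)\right).
\end{equation*}
Then $b+\psi_{A'}$ is convex. For $v\in\V(L,A,\eta)$ define
$v^*:=\max(v,b)-2\eta L^2$ on $P$ and $v^*:=0$ outside $P$. Near the
boundary of $P$ we have $b=2\eta L^2>v$, so $v^*$ vanishes there. Hence
$v^*+\psi_{A'}$ is locally convex on $\R^D$, and $v^*\in\U(P,A')$. On
$Q_L$ we have $b<v$, so $v^*=v-2\eta L^2$ there.

Fix a finitely supported prior on $\V(L,A,\eta)$, and put
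$t_0:=t/(1+\lambda)$. Let $Z'$ be a fictitious observation of $v^*$ on
the shell $P\setminus Q_L$, in independent white noise of intensity
$t_0$. The pair $(Z_{t_0},Z')$ amounts to an observation of $v^*$ on all
of $P$. By~\eqref{dirichlet.eq},
\begin{equation*}
m'(t_0)\leq\kappa(1+\tau)^DL^D(\det A')^\gamma t_0^{-2\gamma}.
\end{equation*}
The shell has volume at most $2^D\tau L^D$. Inequalities~\eqref{yb}
and~\eqref{entropy} with $\epsilon=\tau^{-\gamma}$ give
\begin{equation*}
I(\theta;Z')\leq CL^D(\epsilon^{-D/2}+\tau\epsilon^2)
=2CL^D\tau^{D/(D+4)},
\end{equation*}
where $C$ depends only on $D$, $\Lambda$ and $t_+$. Theorem~\ref{side}
with $t_1=t$ now bounds $m(t)/L^D$ by
\begin{equation*}
\kappa(1+\tau)^D(1+\lambda)^{2\gamma}(\det A')^\gamma t^{-2\gamma}
+\frac{8C\tau^{D/(D+4)}}{\lambda t_-}.
\end{equation*}
Choose first $\lambda$ and then $\tau$ small, and apply Lemma~\ref{net}.
\end{IEEEproof}
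Let us comment on this proof. The function $v^*$ depends on $v$ in a
nonlinear way, and the statistician has no data on it in the shell. Such
data could conceivably reveal a great deal about $v$ far from the shell.
The global entropy bound rules this out for all priors at once, with no
assumption of spatial independence.

\section{Bounds involving curvature}\label{curv}
In this section we study the regression model
\begin{equation}\label{reg}
Y_i=g(X_i)+s(X_i)\xi_i,\qquad i=1,\dots,n,
\end{equation}
where the $X_i$ are independent with density $p$ on $[-4,4]^D$. They may
also fall outside this cube, in which case our estimators ignore them.
The known functions $p$ and $s$ are positive and continuous on the cube.
The unknown $g$ lies in $\C(\Gamma)$, the class of convex
$\Gamma$-Lipschitz functions on $\R^D$ with $|g(0)|\leq\Gamma$. The loss
is $\int_\Omega w(\hat g-g)^2$, where $\Omega:=[-1,1]^D$ and $w$ is
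positive and continuous. Put
\begin{equation*}
J:=p/s^2,\qquad W:=wJ^{-2\gamma}.
\end{equation*}

We recall some facts about a convex function $g$.
\begin{enumerate}
\item It has a second order Taylor expansion at almost every point. The
matrix $\nabla^2g(x)$ of this expansion is the density of the absolutely
continuous part of the distributional Hessian, and the singular part is
positive semidefinite~\cite[Chapter 6]{EG}.
\item The Monge-Amp\`ere measure $\nu_g(E):=|\partial g(E)|$ converges
weakly under locally uniform convergence of $g$~\cite[Chapter 1]{Gut}.
Its absolutely continuous part has density
$\det\nabla^2g$~\cite[Section 4]{McCann}. On $\C(\Gamma)$ its total mass
is at most $(2\Gamma)^D$.
\item Convex functions that converge to a finite limit on a dense subset
of an open convex set converge locally uniformly~\cite[Theorem
10.8]{Rock}.
\end{enumerate}
The risk will be governed by the functional
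\begin{equation*}
\Phi(g):=\int_\Omega W(\det\nabla^2g)^\gamma\,dx,
\end{equation*}
which is bounded on $\C(\Gamma)$ by H\"older's inequality. For positive
continuous $\phi$ on $\Omega$, let
\begin{equation*}
\Phi_\phi(g):=\gamma\int_\Omega\phi\,d\nu_g
+(1-\gamma)\int_\Omega(W\phi^{-\gamma})^{1/(1-\gamma)}dx.
\end{equation*}
The following lemma follows Lutwak's treatment of affine surface
area~\cite{Lutwak}.

\begin{lemma}\label{usc}
We have $\Phi=\inf_\phi\Phi_\phi$. Each $\Phi_\phi$, and hence $\Phi$, is
upper semicontinuous on $\C(\Gamma)$ under locally uniform convergence.
\end{lemma}
\begin{IEEEproof}
Young's inequality gives, for $z\geq0$,
\begin{equation}\label{young}
Wz^\gamma\leq\gamma\phi z+(1-\gamma)(W\phi^{-\gamma})^{1/(1-\gamma)},
\end{equation}
with equality when $\phi=Wz^{\gamma-1}$. So $\Phi\leq\Phi_\phi$.
Conversely, put $z:=\det\nabla^2g$ and let $\phi_k$ be $Wz^{\gamma-1}$
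truncated to $[1/k,k]$. Redefine it as $1/k$ on a Lebesgue null set
carrying the singular part of $\nu_g$. Then
\begin{equation*}
\Phi_{\phi_k}(g)\leq\Phi(g)+\frac{\nu_g(\Omega)}k
+\int_\Omega(Wk^{-\gamma})^{1/(1-\gamma)}.
\end{equation*}
By Lusin's theorem, $\phi_k$ is a limit, $(\nu_g+dx)$-almost everywhere,
of continuous functions with values in $[1/k,k]$. This proves the
formula. Semicontinuity follows from the weak continuity of $\nu_g$,
because $\Omega$ is closed.
\end{IEEEproof}

We begin with the lower bound.

\begin{theorem}\label{lower}
Let $g_0$ be a $C^2$ convex function with $\nabla^2g_0\succ0$ on
$\Omega$, and let $\delta>0$. There are finitely supported priors on
convex functions $g$ with the following properties. The difference
$g-g_0$ is supported in the interior of $\Omega$, and its uniform norm
and Lipschitz constant tend to zero uniformly over the support of the
prior. For every sequence of estimators,
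\begin{equation}\label{lower.eq}
n^{2\gamma}\int_\Omega w(\hat g-g)^2\geq\kappa\Phi(g_0)-\delta
\end{equation}
with probability tending to one under the joint law of $g$ and the data.
\end{theorem}
\begin{IEEEproof}
Let $\delta'>0$. By Lemma~\ref{net} there are $L$ and a prior $\pi$ on
finitely many $\tilde v_j\in\U(Q_L,I)$ whose Bayes risk at intensity 1 is
at least $(\kappa-\delta')L^D$. Choose finitely many disjoint closed
cubes $F$ in the interior of $\Omega$, and constants $A_F\succ0$, $J_F$
and $w_F$ with $\nabla^2g_0\succeq A_F$, $J\leq J_F$ and $w\geq w_F$ on
$F$, such that
\begin{equation}\label{riemann}
\sum_F|F|w_F(\det A_F)^\gamma J_F^{-2\gamma}\geq\Phi(g_0)-\delta'.
\end{equation}
This is possible by uniform continuity.

For each $F$, define $a$ and $B$ by~\eqref{scale} with $A=A_F$ and
$t=nJ_F$. Fill $F$, up to a volume tending to zero, with translates
$P=x_P+B^{-1}Q_L$ having disjoint interiors. On each $P$ add to $g_0$ one
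of the functions $v_j(x):=a\tilde v_j(B(x-x_P))$, with $j$ drawn from
$\pi$ independently for different $P$. The result is convex
by~\eqref{hess}. The perturbation has uniform norm $O(a)$ and Lipschitz
constant $O(\sqrt a)$, where $a\asymp n^{-\gamma}$.

Given the design, the observations in $P$ form a Gaussian shift
experiment for the index $j$, with Gram matrix
\begin{equation*}
G_{jk}=\sum_{i:X_i\in P}v_j(X_i)v_k(X_i)/s(X_i)^2.
\end{equation*}
Since $nJ_Fa^2=\det B$, the mean of $G_{jk}$ is
$(J(x_P)/J_F)\int\tilde v_j\tilde v_k+o(1)$, and its variance is
$O(n|P|a^4)=O(a^2)$. Both estimates are uniform in $P$. The Bayes risk
is continuous in the Gram matrix, since the means may be taken to be the
columns of $G^{1/2}$. Also $J(x_P)/J_F\leq1$. So the posterior risk $V_P$
for squared $L^2(P)$ loss satisfies
\begin{equation}\label{vp}
\E[V_P\mid X_1,\dots,X_n]\geq a^2|P|(\kappa-\delta'-e_P),
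\end{equation}
where $e_P\geq0$ and $\max_P\E e_P\to0$.

Truncating $\hat g-g_0$ to the range of the perturbations does not
increase the loss, so we may assume that the losses
$\ell_P:=\int_P(\hat g-g)^2$ are $O(n^{-2\gamma}|P|)$. Given the data,
they are independent with means at least $V_P$. Given the design, the
$V_P$ are independent and are also $O(n^{-2\gamma}|P|)$. Since
$\sum|P|^2\to0$, two applications of Chebyshev's inequality,
with~\eqref{vp} and~\eqref{riemann}, give
\begin{equation*}
n^{2\gamma}\sum_F\sum_{P\subset F}w_F\ell_P
\geq(\kappa-\delta')(\Phi(g_0)-\delta')-o(1)
\end{equation*}
in probability. It remains to take $\delta'$ small.
\end{IEEEproof}
The proof is unaffected if the estimator also uses variables that, given
the design, are independent of the perturbation and of the responses in
$\Omega$.

The upper bound needs a preliminary estimator whose error has the right
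order in a norm stronger than $L^2$. We use the fact that the average of
a convex function over a symmetric set is at least its value at the
center. This one-sidedness has been exploited in one variable
in~\cite{Dumbgen} and~\cite{CGW}. In statements about running time, an
operation is an arithmetic operation, a comparison, or an evaluation of
an elementary function or of one of the known functions in the model.
The dimension is fixed.

\begin{lemma}\label{pilot}
There is a piecewise constant estimator $\bar g$, computable in
$O(n^{D^2+3})$ operations, such that
\begin{equation*}
\sup_{g\in\C(\Gamma)}\E\int_{2\Omega}|\bar g-g|^3\leq Cn^{-3\gamma}.
\end{equation*}
\end{lemma}
\begin{IEEEproof}
Constants may depend on $D,\Gamma,p,s$. Let $\epsilon:=n^{-\gamma}$,
$\tau_k:=2^k\epsilon$ and $\lambda_k:=2^{k(D+3)/2}$. Here
$0\leq k\leq k_*$, where $k_*$ is the largest $k$ with $\tau_k\leq1$. Let
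$\mathcal P_k$ be the family $\mathcal P(\tau_k,\lambda_k)$ of
Theorem~\ref{shapes}. For $x\in2\Omega$ and $P\in\mathcal P_k$ put
\begin{equation*}
S_P(x):=\frac1{n|P|}\sum_{i:X_i\in x+P}\frac{Y_i}{p(X_i)}.
\end{equation*}
Its mean is the average of $g$ over $x+P$, which is at least $g(x)$. We
have $n|P|\geq c\tau_k^{-2}2^{k/2}\geq c$. Rosenthal's
inequality~\cite{Rosenthal} therefore gives, for every $l\geq3$,
\begin{equation*}
\E|S_P-\E S_P|^l\leq C_l(n|P|)^{-l/2}\leq C_l'(\tau_k2^{-k/4})^l.
\end{equation*}
Let $N(x):=\max_{k}\max_{P\in\mathcal P_k}(|S_P(x)-\E S_P(x)|-\tau_k)_+$.
For $l$ large enough,
\begin{equation*}
\E N(x)^3\leq C\sum_k\lambda_k^{D^2}\tau_k^32^{-kl/4}\leq C\epsilon^3.
\end{equation*}

Cut $2\Omega$ into equal cubes of side $4/\lceil4/\epsilon\rceil$. On the
cube with center $\bar x$, let $\bar g$ be
\begin{equation*}
\min_k\min_{P\in\mathcal P_k}\left(S_P(\bar x)+\tau_k\right),
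\end{equation*}
truncated to $[-\Gamma',\Gamma']$, where $\Gamma':=\Gamma(1+2\sqrt D)$
bounds $|g|$ on $2\Omega$. Then $\bar g\geq g(\bar x)-N(\bar x)$.

For $x$ in this cube, let $k(x)$ be the least $k\leq k_*$ for which $x$
lies outside the exceptional set of Theorem~\ref{shapes}, and let
$k(x):=k_*+1$ if there is none. In the first case some
$P\in\mathcal P_{k(x)}$ has $\E S_P(x)\leq g(x)+\tau_{k(x)}$. Replacing
$x$ by $\bar x$ changes $g$ and $\E S_P$ by at most $C\epsilon$. In the
second case $2^{k(x)}\epsilon>1$. So in both cases
\begin{equation*}
|\bar g(x)-g(x)|\leq C2^{k(x)}\epsilon+N(\bar x).
\end{equation*}
The set $\{k(x)>k\}$ has measure at most $C2^{-k(D+3)}$, so
$\int2^{3k(x)}dx\leq C$. This proves the risk bound. There are $O(n^2)$
centers and, since $\lambda_{k_*}\leq n$, there are $O(n^{D^2})$ sets
$P$. Each $S_P$ costs $O(n)$ operations.
\end{IEEEproof}

\begin{theorem}\label{upper}
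For every $\delta>0$ there are estimators $\hat g$, computable in
$O(n^{D^2+3})$ operations, such that
\begin{equation}\label{upper.eq}
\limsup_{n\to\infty}n^{2\gamma}\E_{g_n}\int_\Omega w(\hat g-g_n)^2
\leq\kappa\Phi(g)+\delta
\end{equation}
whenever $g_n\in\C(\Gamma)$ converge pointwise to $g$.
\end{theorem}
The estimator uses a small part of the sample to find blocks on which
$g$ is nearly quadratic. It then applies a rule of the form~\eqref{rule}
on each block. Only finitely many rules are needed, and they do not
depend on $n$.
\begin{IEEEproof}
Let $\delta<1/2$. We shall prove~\eqref{upper.eq} with $C\delta$ in place
of $\delta$, where $C$ does not depend on $\delta$. Until the last
paragraph, $g$ is an arbitrary element of $\C(\Gamma)$, and every $o(1)$
is uniform in $g$.

\emph{Choice of constants.} Compute $\bar g$ from the first
$\lceil\delta n\rceil$ observations, and let $n'$ be the number of
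remaining ones. Put $r:=(n')^{-1/(D+4)}$, $\epsilon:=r^2$ and
$e:=\bar g-g$. By Lemma~\ref{pilot},
\begin{equation}\label{third}
\E\int_{2\Omega}|e|^3\leq C_1\epsilon^3,
\end{equation}
where $C_1$ depends on $\delta$. Let $T:=C_1/\delta$, and choose
$\beta>0$ with $C_1^{2/3}\beta^{1/3}+T^2\beta\leq\delta$. Let $\Lambda$
be the number that Theorem~\ref{flat} assigns to $\beta$.

Take $\eta$ from Theorem~\ref{free}, with $[t_-,t_+]$ the range of $J$ on
$\Omega$. Decrease $\eta$ if necessary, and then choose $\eta_0>0$, so
that the following two statements hold for all convex $G$ on $3Q_1$ and
all $0\preceq A\preceq\Lambda I$.
\begin{enumerate}
\item[(a)] If $|G-\psi_A|\leq\eta$ on $2Q_1$, then
$(\det A)^\gamma\leq\nu_G(\operatorname{int}Q_1)^\gamma+\delta$.
\item[(b)] If the root mean square of $G-\psi_A$ over $3Q_1$ is at most
$4\eta_0$, then $|G-\psi_A|\leq\eta$ on $2Q_1$.
\end{enumerate}
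Such a choice is possible. Otherwise there would be a sequence of
counterexamples with convergent matrices $A$, contradicting fact 2 for
(a) and, along an almost everywhere convergent subsequence, fact 3 for
(b).

Let $\mathcal A$ be a finite subset of $\{0\preceq A\preceq\Lambda I\}$
such that every $\psi_A$ in this range is within $\eta_0$ on $3Q_1$ of
some $\psi_{A'}$ with $A'\in\mathcal A$. Let $j_*$ be the integer that
Theorem~\ref{flat} assigns to $\beta$ and $\eta_0$. A large constant $L$
will be chosen below.

\emph{The blocks.} Consider the cubes of Theorem~\ref{flat} with
$\ell_0:=2^{j_*}Lr$. Their sides are $\ell=2^jLr$, $0\leq j\leq j_*$.
Call such a cube $Q$ \emph{accurate} if the root mean square of $e$ over
$3Q$ is at most $\eta_0\ell^2$. Call it \emph{accepted} if there is a
quadratic polynomial $\psi_Q$, with Hessian $A_Q\in\mathcal A$, such that
the root mean square of $\bar g-\psi_Q$ over $3Q$ is at most
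$3\eta_0\ell^2$. Acceptance is decided from the data, by fitting an
affine function by least squares for each $A\in\mathcal A$. The
\emph{blocks} are the maximal accepted cubes. Their interiors are
disjoint.

For large $n$, Markov's inequality and~\eqref{third} bound the expected
total volume of the inaccurate cubes by
\begin{equation*}
\sum_{j\geq0}\frac{\E\int_{2\Omega}e^2}{(\eta_04^jL^2\epsilon)^2}
\leq\frac{CC_1^{2/3}}{\eta_0^2L^4}.
\end{equation*}
Choose $L$ to make this at most $\beta$. A cube that is accurate, and is
flat in the sense of Theorem~\ref{flat}, is accepted. Hence a point that
lies in a flat cube and in no inaccurate cube lies in an accurate block.
The set $H$ of points of $\Omega$ lying in no accurate block therefore
satisfies
\begin{equation}\label{bad}
\E|H|\leq2\beta.
\end{equation}

\emph{Estimation on a block.} Let $Q$ be a block with center $x_Q$ and
side $\ell=L'r$, and put
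\begin{equation*}
v(y):=(g-\psi_Q)(x_Q+ry)/\epsilon.
\end{equation*}
If $Q$ is accurate, then (b) gives $v\in\V(L',A_Q,\eta)$. By
Theorem~\ref{free} and Lemma~\ref{net}, for each $L'$, $A\in\mathcal A$
and $t\in[t_-,t_+]$ there is a rule~\eqref{rule} whose risk on
$\V(L',A,\eta)$ is at most~\eqref{free.eq} with $2\delta$ in place of
$\delta$. The risk of a fixed rule is continuous in the true intensity
and in the functions $v_j\in L^2(Q_{L'})$, uniformly over the class. So,
with $3\delta$ in place of $2\delta$, we may take the $v_j$ to be step
functions, and by compactness finitely many rules serve all $t$.

Select the rule $\Psi$ that serves $L'$, $A_Q$ and $t=J(x_Q)$. From the
remaining $n'$ observations compute
\begin{equation*}
\hat\zeta_j:=\frac1{n'r^D}\sum_{i:X_i\in Q}
v_j\left(\frac{X_i-x_Q}r\right)\frac{Y_i-\psi_Q(X_i)}{\epsilon p(X_i)},
\end{equation*}
and put $\tilde g(x_Q+ry):=\psi_Q(x_Q+ry)+\epsilon\Psi(\hat\zeta)(y)$ for
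$y\in Q_{L'}$.

Condition on the first part of the sample, and suppose that $Q$ is
accurate. Then $\hat\zeta_j$ has mean $\int v_jv$. Since
$n'r^D\epsilon^2=1$, the covariance of $\hat\zeta_j$ and $\hat\zeta_k$ is
$J(x_Q)^{-1}\int v_jv_k+o(1)$, and the third absolute moments of the
summands add up to $O(\epsilon)$. The function
$\zeta\mapsto\|\Psi(\zeta)-v\|^2$ is bounded and Lipschitz, uniformly in
$v$. By Lyapunov's central limit theorem, its expectation differs from
the white noise risk by $o(1)$, uniformly in $Q$ and $v$. Using (a), we
conclude that for large $n$ the conditional expectation of
$\epsilon^{-2}\int_Qw(\tilde g-g)^2$ is at most
\begin{equation}\label{block}
|Q|\left[\kappa W(x_Q)
\left(\frac{\nu_g(\operatorname{int}Q)}{|Q|}\right)^\gamma+C\delta\right].
\end{equation}

\emph{The risk.} On the blocks let $\hat g$ be $\tilde g$ truncated to
$[\bar g-T\epsilon,\bar g+T\epsilon]$, and elsewhere let
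$\hat g:=\bar g$. Always $|\hat g-g|\leq|e|+T\epsilon$. Where
$|e|\leq T\epsilon$, the truncation does not increase the error. So
\begin{multline*}
(\hat g-g)^2\leq(\tilde g-g)^21_{\Omega\setminus H}
+4e^21\{|e|>T\epsilon\}\\
+2(e^2+T^2\epsilon^2)1_H.
\end{multline*}
By~\eqref{third}, \eqref{bad}, H\"older's inequality and the choice of
$T$ and $\beta$, the last two terms contribute at most
$C\delta\epsilon^2$ to the risk.

For the first term, fix a positive continuous $\phi$.
Apply~\eqref{young} at $x_Q$ in~\eqref{block}, and sum over the accurate
blocks. Their interiors are disjoint and their diameters tend to zero.
Uniform continuity of $\phi$ and $W$, and the bound on the mass of
$\nu_g$, give
\begin{equation*}
\epsilon^{-2}\E\int_\Omega w(\hat g-g)^2
\leq\kappa\Phi_\phi(g)+C\delta+o(1).
\end{equation*}

Now apply this to $g_n$, let $n\to\infty$, and take the infimum over
$\phi$ using Lemma~\ref{usc}. Since
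$n^{2\gamma}\epsilon^2\to(1-\delta)^{-2\gamma}$ and $\Phi$ is bounded, we
obtain~\eqref{upper.eq} with $C\delta$. After $\bar g$ has been computed
there are $O(n)$ cubes to process, at a cost of $O(n^2)$ each. The value
of $\hat g$ at any point is then available at no greater cost.
\end{IEEEproof}

\begin{corollary}\label{regcor}
Let $g\in\C(\Gamma')$ with $\Gamma'<\Gamma$. Let $R_n(g,\rho)$ be the
minimax risk in~\eqref{reg} over the functions in $\C(\Gamma)$ that are
within $\rho$ of $g$ on $[-4,4]^D$. Then the upper and lower limits of
$n^{2\gamma}R_n(g,\rho)$ both tend to $\kappa\Phi(g)$ as
$\rho\downarrow0$.
\end{corollary}
\begin{IEEEproof}
The upper bound follows from Theorem~\ref{upper}, the compactness of
$\C(\Gamma)$, and the fact that $\Phi$ depends only on values in
$\Omega$. For the lower bound, let $g_j$ be the mollification of $g$ at
scale $1/j$, plus $\sqrt{1+|x|^2}/j$. Its Hessian dominates the
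mollification of $\nabla^2g$, which converges almost everywhere. So
$\liminf\Phi(g_j)\geq\Phi(g)$ by Fatou's lemma. Apply
Theorem~\ref{lower} to $g_j$ with $j$ large.
\end{IEEEproof}

\section{Reconstruction of convex bodies}\label{bodies}
We return to the model~\eqref{model}. Extend $h_K$ to a positively
homogeneous convex function on $\R^d$. For almost every $u\in S^{d-1}$,
the curvature function $f_K(u)$ is the determinant of $\nabla^2h_K(u)$
restricted to $u^\perp$. It is the density of the absolutely continuous
part of the surface area measure of $K$, so its integral is at most the
surface area of $K$~\cite[Section 10.5]{Schneider}. The definition makes
sense for all compact convex sets, and $f_K=0$ almost everywhere if $K$
has empty interior. Put
\begin{equation*}
\Phi(K):=\int_{S^{d-1}}f_K^\gamma\,(\sigma^2/q)^{2\gamma}\,du.
\end{equation*}
The two parts of the following theorem together give~\eqref{headline}.

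\begin{theorem}\label{main}
(i) For every convex body $K$ and every $\rho>0$,
\begin{equation*}
\liminf_{n\to\infty}n^\gamma\inf_{\hat h}\sup_{K'\in\N_\rho(K)}
\E_{K'}\|\hat h-h_{K'}\|_2\geq\sqrt{\kappa\Phi(K)}.
\end{equation*}
(ii) For every $\Gamma>0$ and $\delta\geq0$ there are estimators $\hat h$
such that
\begin{equation}\label{main.eq}
\limsup_{n\to\infty}n^{2\gamma}\E_{K_n}\|\hat h-h_{K_n}\|_2^2
\leq\kappa\Phi(K)+\delta
\end{equation}
whenever $K_n\in\K^d(\Gamma)$ converge to a compact convex set $K$ in the
Hausdorff metric. If $\delta>0$, they can be computed in $O(n^{D^2+3})$
operations.
\end{theorem}
\begin{IEEEproof}
Radial projections of the $2d$ faces of $[-1,1]^d$ tile the sphere.
Consider the face $\{(x,1):x\in\Omega\}$. Write $z:=(1+|x|^2)^{1/2}$ and
$u:=(x,1)/z$, so that $du=z^{-d}dx$. The function
\begin{equation*}
g(x):=h_K((x,1))=zh_K(u)
\end{equation*}
belongs to $\C(\Gamma)$ when $K\in\K^d(\Gamma)$. Multiply by $z$ the
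responses whose directions lie in the corresponding open hemisphere.
This gives the model~\eqref{reg}, and the loss on this part of the sphere
becomes the loss of section~\ref{curv}, with
\begin{equation*}
p=q(u)z^{-d},\qquad s=\sigma z,\qquad w=z^{-d-2}.
\end{equation*}
The Hessian of $h_K$ at $(x,1)$ annihilates $u$, and its adjugate is
$z^{-D}f_K(u)uu^T$. The last diagonal entry of the adjugate gives
$\det\nabla^2g(x)=z^{-d-1}f_K(u)$. Since $\gamma(d+3)=2$, we find
\begin{equation*}
W(\det\nabla^2g)^\gamma dx=f_K^\gamma(\sigma^2/q)^{2\gamma}du.
\end{equation*}
Thus $\Phi(K)$ is the sum of the functionals $\Phi(g)$ over the $2d$
faces. In particular it is upper semicontinuous. Applying
Theorem~\ref{upper} on each face proves (ii) for $\delta>0$.

For $\delta=0$, note that the compact convex subsets of the ball form a
compact metric space. Choose continuous functions $V_k$ on this space
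that decrease to $\kappa\Phi$. By compactness and~\eqref{main.eq}, there
are $n_1<n_2<\cdots$ such that, for $n\geq n_k$, the estimator for
$\delta=1/k$ has risk at most $n^{-2\gamma}(V_k(K')+2/k)$ at every
$K'\in\K^d(\Gamma)$. Use this estimator for $n_k\leq n<n_{k+1}$. Then the
left hand side of~\eqref{main.eq} is at most $V_k(K)$ for every $k$.

For (i), suppose first that $h_K$ is smooth away from the origin, with
Hessian positive definite on $u^\perp$ for every $u$. Use the priors of
Theorem~\ref{lower} independently on the $2d$ faces. The perturbations
are supported in the interiors of the faces. So the perturbed function,
extended by homogeneity, is locally convex away from the origin. It is
therefore convex on every line that misses the origin, and by continuity
on all lines. For large $n$ it is the support function of a body in
$\N_\rho(K)$. By the remark after Theorem~\ref{lower},
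inequality~\eqref{lower.eq} holds on all the faces with probability
tending to one. Summing and taking square roots gives (i).

For general $K$, let $\mu_j$ be probability measures with smooth
densities on the rotation group, with supports shrinking to the identity.
Define $K_j$ by
\begin{equation*}
h_{K_j}(y):=\int h_K(\vartheta^{-1}y)\,d\mu_j(\vartheta)+|y|/j.
\end{equation*}
These bodies are of the kind just treated, and $K_j\to K$. By fact 1,
\begin{equation*}
\nabla^2h_{K_j}(y)\succeq\int\vartheta\,
\nabla^2h_K(\vartheta^{-1}y)\,\vartheta^Td\mu_j(\vartheta)
\end{equation*}
almost everywhere. The right hand side converges to $\nabla^2h_K$ in
$L^1(S^{d-1})$, hence almost everywhere along a subsequence. Fatou's
lemma gives $\liminf\Phi(K_j)\geq\Phi(K)$ along that subsequence. Since
$\N_{\rho/2}(K_j)\subset\N_\rho(K)$ for large $j$, the proof is complete.
\end{IEEEproof}
The estimator $\hat h$ need not be a support function. Projecting it in
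$L^2$ onto the closed convex set of support functions of compact convex
subsets of the ball makes it one, and does not increase the loss.

\begin{corollary}\label{global}
Let $K_0$ be a convex body and let $\mathcal L$ be the class of convex
bodies contained in $K_0$. Then
\begin{equation*}
\lim_{n\to\infty}n^{2\gamma}R_n(\mathcal L)
=\kappa\max_{K\in\mathcal L}\Phi(K).
\end{equation*}
The minimax risk for the loss $\|\hat h-h_K\|_2$ is asymptotic to
$\sqrt{R_n(\mathcal L)}$.
\end{corollary}
\begin{IEEEproof}
By semicontinuity, $\Phi$ attains its maximum over the compact convex
subsets of $K_0$. The maximum is positive, so it is attained at a body
$K$. The upper bounds follow from Theorem~\ref{main}(ii), compactness and
Jensen's inequality. Shrinking $K$ by a factor $\lambda<1$ toward an
interior point of $K_0$ gives a body with a neighborhood inside
$\mathcal L$, and multiplies $\Phi$ by $\lambda^{D\gamma}$. Apply
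Theorem~\ref{main}(i) and let $\lambda\uparrow1$.
\end{IEEEproof}

Let us now work out what these results say in particular cases.

\begin{example}[Bodies in a ball]\normalfont
Let $\omega$ be the area of $S^{d-1}$ and let $q=1/\omega$. A body in
$\K^d(\Gamma)$ has surface area at most $\omega\Gamma^D$. By Jensen's
inequality, $\int f_K^\gamma\leq\omega\Gamma^{D\gamma}$, with equality
for the ball itself. Hence
\begin{equation*}
R_n(\K^d(\Gamma))\sim\kappa_{d-1}\,\omega^{\frac{d+7}{d+3}}\,
\Gamma^{\frac{2(d-1)}{d+3}}\left(\frac{\sigma^2}n\right)^{\frac4{d+3}}.
\end{equation*}
The square root of the right hand side has the same powers of $\sigma$,
$\Gamma$ and $n$ as the lower bound of~\cite[Theorem V.1]{G11}.
\end{example}

\begin{example}[Polytopes and rounded polytopes]\normalfont
For a polytope, $f_K=0$ almost everywhere. The risk of our estimator is
then $o(n^{-4/(d+3)})$ along every sequence of bodies converging to it,
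however curved those bodies are. If $K$ is the sum of a polytope and a
ball of radius $\rho$, then $f_K=\rho^D$ almost everywhere. To first
order, such a body is exactly as hard to reconstruct as the ball alone.
\end{example}

\begin{example}[Choice of directions]\normalfont
Suppose that $f_K$ is positive and continuous. By H\"older's inequality,
$\Phi(K)$ is minimized over the design densities by
$q\propto f_K^{2/(d+7)}$, and the minimum equals
\begin{equation*}
\sigma^{8/(d+3)}\left(\int f_K^{2/(d+7)}du\right)^{(d+7)/(d+3)}.
\end{equation*}
So directions normal to the flatter parts of the boundary should be
sampled more often. Taking $K$ to be the ball shows that, among the
designs considered here, the uniform one is asymptotically minimax for
$\K^d(\Gamma)$.
\end{example}

\section{Two approximation results for convex functions}\label{geom}
It remains to prove the two theorems used in section~\ref{curv}.
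Constants in this section depend only on $D$ and $\Gamma$ unless stated
otherwise.

The first theorem says that, around most points, a convex function is
nearly affine on a set of large volume. These sets play the role of the
Macbeath regions in the cap covering theorem of B\'ar\'any and
Larman~\cite{BL}. Our proof uses the gradient of a logarithmic Laplace
transform as a change of variables, a technique we take from
Klartag~\cite{Klartag}.

\begin{theorem}\label{shapes}
For $0<\tau\leq1$ and $\lambda\geq1$ there is an explicit family
$\mathcal P(\tau,\lambda)$ of at most $C\lambda^{D^2}$ parallelepipeds
centered at the origin, each contained in the ball of radius
$\sqrt{2\tau}$ and of volume at least $c\tau^{D/2}/\lambda$, with the
following property. For every $g\in\C(\Gamma)$, and every $x\in2\Omega$
outside an exceptional set of measure at most $C\lambda^{-2}$, there is
$P\in\mathcal P(\tau,\lambda)$ such that the average of $g$ over $x+P$ is
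at most $g(x)+\tau$.
\end{theorem}
\begin{IEEEproof}
Let $G(x):=g(x)+|x|^2/2$, and let $G^*$ be its Legendre transform. It is
continuously differentiable and grows quadratically. Also
$|z-\nabla G^*(z)|\leq\Gamma$ for all $z$, because this vector is a
subgradient of $g$ at $\nabla G^*(z)$. Put
\begin{equation*}
e_x(z):=G(x)+G^*(z)-\ip xz,\quad T_x:=\{z:e_x(z)\leq\tau\}.
\end{equation*}
The function $e_x$ is convex and nonnegative, and it vanishes at any
$z_0\in\partial G(x)$. So $T_x$ is a convex body. We claim that
\begin{equation}\label{square}
\int_{2\Omega}|T_x|^2dx\leq C\tau^D.
\end{equation}

Let $\bar z(x)$ and $\Sigma(x)$ be the mean and covariance matrix of the
probability density proportional to $\exp(-e_x(z)/\tau)$. The map
$\bar z$ is the gradient of the strictly convex function
\begin{equation*}
x\mapsto\tau\log\int\exp\left(\frac{\ip xz-G^*(z)}\tau\right)dz.
\end{equation*}
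It is therefore injective, and its derivative is $\Sigma/\tau$.
Integration by parts shows that $\nabla G^*$ has mean $x$ under this
density. Hence $|\bar z(x)-x|\leq\Gamma$, and
\begin{equation*}
\int_{2\Omega}\det(\Sigma(x)/\tau)\,dx=|\bar z(2\Omega)|\leq C.
\end{equation*}
The density is at most $\exp(1)/|T_x|$, so its differential entropy is at
least $\log|T_x|-1$. The entropy is at most that of the Gaussian density
with the same covariance. Thus $|T_x|^2\leq C\det\Sigma(x)$,
and~\eqref{square} follows.

Take the exceptional set to be $\{x:|T_x|>\lambda\tau^{D/2}\}$, and fix
$x$ outside it. Choose a simplex of largest volume in $T_x$. Let $z_1$ be
one of its vertices, and let the columns of $V$ be the edges at $z_1$.
Then $|\det V|\leq D!\,|T_x|$. By maximality and Cramer's rule,
$T_x\subset z_1+V[-1,1]^D$. Put $M:=(\tau/2D)(V^T)^{-1}$, so that
$|\det M|\geq c\tau^{D/2}/\lambda$.

Let $y\in M[-1,1]^D$. Then $\ip y{z-z_0}\leq\tau$ for all $z\in T_x$. If
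$e_x(z)=b\tau$ with $b>1$, then $z_0+(z-z_0)/b\in T_x$ by convexity, so
$\ip y{z-z_0}\leq e_x(z)$. Therefore
\begin{align*}
&G(x+y)-G(x)-\ip{z_0}y\\
&\qquad=\sup_z\left(\ip y{z-z_0}-e_x(z)\right)\leq\tau.
\end{align*}
Since $z_0-x\in\partial g(x)$, this gives
\begin{equation*}
0\leq g(x+y)-g(x)-\ip{z_0-x}y\leq\tau-|y|^2/2.
\end{equation*}
In particular $|y|\leq\sqrt{2\tau}$. Moreover, the average of $g$ over
$x+P$ is at most $g(x)+\tau$ for every symmetric $P\subset M[-1,1]^D$ of
positive volume.

It remains to discretize. The bounds on $|\det M|$ and on the columns of
$M$ imply $\|M^{-1}\|\leq C\lambda/\sqrt\tau$. Round the entries of $M/2$
to multiples of $c_1\sqrt\tau/\lambda$. If $c_1$ is small enough, the
result is $M'=M(I/2+E)$, where the entries of $E$ are at most $1/(4D)$ in
absolute value. Then $M'[-1,1]^D\subset M[-1,1]^D$ and
$|\det M'|\geq4^{-D}|\det M|$. Let $\mathcal P(\tau,\lambda)$ consist of
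all sets $M'[-1,1]^D$, with entries of $M'$ on this grid, that obey the
stated bounds on radius and volume. Each entry has at most $C\lambda$
possible values.
\end{IEEEproof}

A convex function need not be close to a quadratic at any scale fixed in
advance. The second theorem shows that a bounded number of consecutive
scales always suffices, wherever these scales are placed.

Given $\ell_0>0$ and an integer $j_*$, consider the cubes of the grid of
side $\ell_0$ that lie in $\Omega$, together with their dyadic subcubes
of the next $j_*$ generations. Given $\Lambda$ and $\eta_0$, call such a
cube $Q$ of side $\ell$ \emph{flat} for $g$ if $g$ is within
$\eta_0\ell^2$ on $3Q$ of a quadratic polynomial with Hessian
$0\preceq A\preceq\Lambda I$.

\begin{theorem}\label{flat}
For every $\beta>0$ there is $\Lambda$ with the following property. For
every $\eta_0>0$ there is $j_*$ such that, for all $g\in\C(\Gamma)$ and
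all $\ell_0\leq c\min(\beta,1)$, the flat cubes cover $\Omega$ except for
a set of measure at most $\beta$.
\end{theorem}
\begin{IEEEproof}
The grid cubes miss a volume at most $\beta/3$ of $\Omega$. For a grid
cube with center $x_0$, put $b:=2D\ell_0$ and
\begin{equation*}
\Delta(x_0):=\sum_{i=1}^D\left[g(x_0+be_i)+g(x_0-be_i)-2g(x_0)\right],
\end{equation*}
where the $e_i$ are the coordinate vectors. Along a row of centers in
direction $e_i$, the $i$th terms split into $2D$ telescoping sums, each
at most $2\Gamma b$. There are $O(\ell_0^{1-D})$ rows, so
$\sum\Delta(x_0)\leq C\ell_0^{2-D}$. By Markov's inequality, after
discarding grid cubes of total volume at most $\beta/3$, we may assume
that $\Delta(x_0)\leq\Lambda_0\ell_0^2$, where $\Lambda_0:=C/\beta$.

Let $z_0\in\partial g(x_0)$, and put
\begin{equation*}
G(y):=\ell_0^{-2}\left[g(x_0+\ell_0y)-g(x_0)-\ell_0\ip{z_0}y\right].
\end{equation*}
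This function is convex and nonnegative, and it is at most $\Lambda_0$ at
the points $\pm2De_i$. Their convex hull contains $[-2,2]^D$. Hence therestriction of $G$ to $3Q_1$ lies in the set $\mathcal G$ of convex
functions on $3Q_1$ with values in $[0,\Lambda_0]$ and Lipschitz constant
at most $2\Lambda_0$. This set is compact in the uniform norm. Flatness
is unchanged by the passage from $g$ to $G$.

Put $\beta':=\beta/(3\cdot2^D)$. For $G\in\mathcal G$, integration along
coordinate lines gives
$\int_{Q_1}\operatorname{tr}\nabla^2G\leq4D\Lambda_0$. With
$\Lambda:=8D\Lambda_0/\beta'$, it follows that outside a subset of $Q_1$
of measure at most $\beta'/2$, the function $G$ has a second order Taylor
expansion with Hessian at most $\Lambda I$. Note that $\Lambda$ does not
depend on $\eta_0$.

At each of these points, all sufficiently small dyadic cubes containing
the point are flat with $\eta_0/2$ in place of $\eta_0$. So there is
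$j(G)$ such that cubes of this kind, of generation at most $j(G)$, cover
$Q_1$ up to measure $\beta'$. The same cubes are flat for every function
within $\eta_04^{-j(G)}/2$ of $G$. Finitely many of these neighborhoods
cover $\mathcal G$. Let $j_*$ be the largest of the corresponding
$j(G)$. The remaining grid cubes are then covered up to a total volume
$2^D\beta'=\beta/3$.
\end{IEEEproof}

\section{Conclusion}
We determined the first order minimax risk for reconstructing a convex
body from noisy support function measurements, near every body and in
every dimension. It is an explicit curvature integral multiplied by a
constant $\kappa_{d-1}$, and the same constant governs convex regression.
The bound is attained without knowledge of the curvature, and it is
approached in polynomial time. The upper and lower bounds meet because a
global entropy bound on mutual information makes boundary conditions
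irrelevant.

Our results concern random designs and $L^2$ loss, and the polynomial
time estimator is not meant to be practical. We have not evaluated
$\kappa_{d-1}$, even for $d=2$. Its value, the behavior of least squares
relative to it in low dimensions, and the corresponding constant for
sequentially chosen directions remain to be found.

\end{document}
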